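\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{goal}[thm]{Goal}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\BC}{\mathcal{B}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\PC}{\mathcal{P}}
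\newcommand{\VC}{\mathcal{V}}
\newcommand{\Nt}{\widetilde{\mathcal{N}}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ot}{\otimes}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Wak}{\mathrm{Wak}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\For}{For}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\begin{abstract}
We determine, in every type, the essential image of Gaitsgory's central functor, the morphisms of all degrees between its objects, and the terms of their minimal complexes of Soergel bimodules. Up to elements of length zero, the central sheaves are the only objects of the affine Hecke category which preserve perversity. Morphisms between them are functions on a fiber of the normalized isospectral commuting variety. This proves Elias's conjectures on negative exts and homological parity.
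\end{abstract}

\title{The image of Gaitsgory's central functor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The affine Hecke category and its center}

Bernstein identified the center of an affine Hecke algebra with the representation ring of the dual group. His theorem has two halves: each representation gives a central element, and these elements span the center. Gaitsgory \cite{Ga} categorified the first half. This paper is about the second half, and about the morphisms between central objects, which the Hecke algebra does not see.

Let $G$ be a connected reductive group over $\kk=\overline{\mathbb{Q}}_\ell\cong\mathbb{C}$ whose derived group is simply connected, for example $GL_n$. Write $\g$ for its Lie algebra, $r$ for its rank, $\Lambda$ for its weight lattice, and $W=W_\fin\ltimes\Lambda$ for the extended affine Weyl group. Let $\Omega\subset W$ be the subgroup of elements of length zero. Let $\check G$ be the split dual group over $\F_q$, with affine flag variety $\Fl$ and affine Grassmannian $\Gr$.

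\subsection{Versions of the Hecke category}

The geometric version is the Iwahori-equivariant derived category $D$ of $\Fl$ over $\overline{\F}_q$. It has a convolution product $*$ with unit $\one$, and a perverse heart $\PC$ with simple objects $\IC_w$. Gaitsgory's functor is $Z\colon\Rep G\to\PC$.

The algebraic version is the bounded homotopy category $\HC$ of the extended diagrammatic Hecke category, for the realization given by the torus of $\check G$. In the notation of \cite{E} this is the case $\delta=0$. The category $\HC$ has a grading shift $(1)$ and a homological shift $[1]$, and its indecomposable objects in homological degree zero are the shifts of the $B_w$.

We use the standard dictionary which makes $\HC$ a graded version of $D$ (see \cite{BY,HoL}). There is a monoidal, $t$-exact degrading functor $\For\colon\HC\to D$ sending $B_w(k)[c]$ to $\IC_w[k+c]$. A mixed perverse sheaf $M$ whose composition factors are Tate twists of the $\IC_w$ determines a perverse complex $\mathcal M$, whose terms are the layers of the weight filtration. For two such sheaves,
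\begin{equation}\label{eq:dict}
\Hom_\HC(\mathcal M,\mathcal M'(k)[c])=\text{the weight $k$ part of }\Ext_D^{k+c}(M,M').
\end{equation}
The \emph{central complex} $\GC(V)$ is the complex determined by $Z(V)$.

\subsection{Elias's program}

Elias \cite{E} began the study of the complexes $\GC(V)$. For $GL_n$ he wrote down the complex $\VC$ of the standard representation and showed that it commutes with all Soergel bimodules. He also found two operators on it, the monodromy $\mu$ of degree $(-2)[2]$ and, for small $n$, an operator $\chi$ of degree $(2)[0]$. His motivation included the conjecture of Gorsky, Negu\c{t} and Rasmussen \cite{GNR}, which relates the finite Hecke category to the Hilbert scheme of the plane. He left three problems open.

\begin{goal}\label{goal:image}
Find the essential image of $\GC$ in the Drinfeld center \cite[\S1.3]{E}. Decide whether every central object is built from Wakimoto complexes, and whether every Wakimoto filtered central object is some $\GC(V)$ \cite[\S1.6]{E}.
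\end{goal}

\begin{goal}\label{goal:homs}
Compute the morphisms of nonzero degree between central complexes. They are conjectured to vanish in negative homological degrees, and in all homological degrees of one parity; these are properties (m) and (n) of \cite[\S1.8]{E}. A stronger form of (m) is conjectured in \cite[\S7.9]{E}.
\end{goal}

\begin{goal}\label{goal:terms}
Describe $\GC(V)$ for the other representations \cite[\S1.7]{E}.
\end{goal}

\subsection{What happens in this paper}

\begin{defn}
An object $M\in D$ is \emph{exact} if $M*(-)$ is $t$-exact. It \emph{commutes with} $N$ if there is some isomorphism $M*N\cong N*M$. It is \emph{Wakimoto filtered} if it is a successive extension of unshifted Wakimoto sheaves. Let $\Wak\subset D$ be the triangulated subcategory generated by the Wakimoto sheaves.
\end{defn}

In \cite{E}, exact objects are said to preserve perverses. Our first theorem says that this property alone almost characterizes the central sheaves. Below, $\nabla_s$ is the costandard sheaf of $s$.

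\begin{thm}\label{thm:image}
Let $M\in D$.
\begin{enumerate}
\item $M$ is exact if and only if $M\cong\bigoplus_{\om\in\Omega}Z(V_\om)*\IC_\om$ for some $V_\om\in\Rep G$, almost all zero.
\item The following are equivalent.
\begin{enumerate}
\item $M\cong Z(V)$ for some $V\in\Rep G$.
\item $M$ is exact and commutes with every Wakimoto sheaf.
\item $M$ is Wakimoto filtered and commutes with $\nabla_s$ for each simple reflection $s\in W_\fin$.
\end{enumerate}
\item Every object of the Drinfeld center of $D$ lies in $\Wak$.
\item Unless $G$ is a torus, the Drinfeld center of $D$ contains a perverse sheaf which is not of the form $Z(V)$.
\end{enumerate}
\end{thm}

The version for $\HC$ is Corollary \ref{cor:graded}.

For the second theorem, consider the variety of commuting pairs $(\mu,\chi)\in\g\times\g$. Its \emph{isospectral} cover also records an ordering of the joint eigenvalues, as a point of $\ft\times\ft$. Let $\XX$ be the normalization of this cover. Let
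\[
S=\bigoplus_{a,b\ge0}S^{a,b}
\]
be the quotient of $\OC(\XX)$ by the $r$ eigenvalues of $\mu$, where $a$ is the degree in $\chi$ and $b$ is the degree in $\mu$.

\begin{thm}\label{thm:homs}
Let $U,U'\in\Rep G$.
\begin{enumerate}
\item There are isomorphisms, taking composition to multiplication,
\[
\Hom_\HC\big(\GC(U),\GC(U')(2a-2b)[2b]\big)\cong\Hom_G(U,U'\ot S^{a,b}),\qquad a,b\geq 0.
\]
There are no nonzero morphisms of any other bidegree.
\item For all $x,y\in W$, all $k$, and all $c<0$, one has $\Hom_\HC(B_x\GC(U),\GC(U')B_y(k)[c])=0$.
\end{enumerate}
\end{thm}

So all three conjectures in Goal \ref{goal:homs} hold, in every type. In bidegree zero the theorem gives $\Hom_G(U,U')$, so $\GC$ is already full as a functor to $\HC$; compare \cite[\S7.6]{E}. The remaining dimensions can be read from the character formula
\begin{equation}\label{eq:char}
\sum_{a,b}q_1^aq_2^b\ch S^{a,b}=\frac1{(1-q_1)^r}\sum_{w\in W_\fin}w\left(\prod_{\alpha>0}\frac{1-q_1q_2e^\alpha}{(1-e^{-\alpha})(1-q_1e^\alpha)(1-q_2e^\alpha)}\right).
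\end{equation}

For the third theorem, let $\Bun$ be the stack of $\check G$-bundles on $\PP^1$ with opposite Borel reductions at $0$ and $\infty$. Its points $E_w$ are indexed by $w\in W$, and the stratum $\Bun^w$ of $E_w$ has codimension $\ell(w)$. Modifying the trivial bundle at the point $1\in\PP^1$ gives a map $u\colon\Gr\to\Bun$. For a dominant weight $\la$ set
\[
\Pi^\la_w=\overline{\Gr^\la}\cap u^{-1}\big(\overline{\Bun^w}\big),\qquad d_w=\dim\Gr^\la-\ell(w).
\]
This projective variety is empty or has pure dimension $d_w$.

\begin{thm}\label{thm:terms}
Let $V_\la$ be irreducible with highest weight $\la$. In homological degree $k$, the minimal complex of $\GC(V_\la)$ is
\[
\bigoplus_{w\in W}B_w(k)\ot\IH^{d_w+k}(\Pi^\la_w).
\]
\end{thm}

For the exterior powers of the standard representation, the $\Pi^\la_w$ are the positroid varieties.

\begin{remark}
Elias also asked for proofs which avoid geometry, and we do not provide them. Theorem \ref{thm:terms} gives the terms of the complexes, but not diagrams for the differentials. Theorem \ref{thm:image} identifies underlying objects, and does not classify the central structures they can carry.
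\end{remark}

\subsection{Earlier work}

Gaitsgory proved that $Z(V)$ is central and exact. Arkhipov and Bezrukavnikov \cite{AB} proved that exact central sheaves are Wakimoto filtered. Theorem \ref{thm:image} supplies the converses, and the proof of its part (3) is their support argument. Ben-Zvi, Nadler and Preygel \cite{BNP} computed the $\infty$-categorical center of a coherent version of the affine Hecke category in terms of the commuting stack. Their theorem explains why commuting pairs appear here, though we do not use it.

Theorem \ref{thm:homs}(1) rests on Bezrukavnikov's equivalence \cite{B3} and on a deep vanishing theorem of Ginzburg \cite{Gi}. Our contribution is to connect the two. Previously, the parity conjecture had been tested by hand for $n=2,3$ in \cite{E}.

Achar and Rider \cite{ARd} recovered $\VC$ using nearby cycles of parity sheaves. G\"ortz and Haines \cite{GH} gave an algorithm and a cohomological formula on $\Fl$ for the composition multiplicities of $Z(V_\la)$, and they obtained the case $\ell(w)=0$ of Theorem \ref{thm:terms}. The link between positroid varieties and affine Schubert varieties is due to Knutson--Lam--Speyer \cite{KLS} and He--Lam \cite{HeL}. We borrow from Nadler and Yun \cite{NY} the idea of moving a Hecke operator to a point with level structure. For recent progress on the Satake side of Elias's program, see \cite{ET}.

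\subsection{Structure of the paper}

In \S\ref{sec:recall} we state the results which we import. In \S\ref{sec:examples} we compare our theorems with the computations of \cite{E}. In \S\ref{sec:wak} we study Wakimoto filtrations, and prove Theorems \ref{thm:image}(3) and \ref{thm:homs}(2). The rest of Theorem \ref{thm:homs} is proved in \S\ref{sec:homs}, the rest of Theorem \ref{thm:image} in \S\ref{sec:image}, and Theorem \ref{thm:terms} in \S\ref{sec:terms}.

\section{Recollections}\label{sec:recall}

A general reference for this section is \cite{AR}. Some of the sources below take $G$ to be semisimple. A central torus only relabels the components of $\Fl$ and adds a polynomial factor to the Ext groups, so their statements carry over.

\subsection{Standard and Wakimoto sheaves}\label{ss:std}

Let $\Delta_w$ and $\nabla_w$ be the standard and costandard sheaves. We normalize them, and $\IC_w$, to have weight zero on the orbit of $w$. The sheaves $\IC_w$ are pointwise pure. The following facts are standard \cite[\S3]{AB}.
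\begin{itemize}
\item If $\ell(yz)=\ell(y)+\ell(z)$ then $\Delta_y*\Delta_z\cong\Delta_{yz}$ and $\nabla_y*\nabla_z\cong\nabla_{yz}$. Also $\Delta_w*\nabla_{w^{-1}}\cong\one$.
\item The objects $\Delta_y*\nabla_z$ and $\nabla_y*\Delta_z$ are perverse for all $y,z$.
\item The Grothendieck ring of $D$ is $\Z[W]$, with $[\Delta_w]=[\nabla_w]=w$.
\end{itemize}
We also use that each $M\in D$ has a left and a right dual, and that these are isomorphic. We write $M^\vee$ for both, so that $\IC_w^\vee=\IC_{w^{-1}}$.

Let $A_0$ be the fundamental alcove and $C_0$ the Weyl chamber containing it. For each chamber $C$ there are objects $J^C_\la$, $\la\in\Lambda$, determined by
\[
J^C_\la*J^C_\nu\cong J^C_{\la+\nu},\qquad J^C_\la=\nabla_{t_\la}\ \text{ for }\la\in\overline C.
\]
The Wakimoto sheaves $J_\la$ are the $J^C_\la$ for $C=C_0$ or $C=-C_0$, according to one's conventions. Either choice will do.

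\subsection{Central sheaves}\label{ss:central}

The functor $Z$ is monoidal, and each $Z(V)$ is exact and central \cite{Ga}. Its pushforward to $\Gr$ is the Satake sheaf of $V$. It is filtered by the objects $J_\la\ot V(\la)$, where $V(\la)$ is the weight space \cite[Theorem 4]{AB}. All of this is compatible with Frobenius, and the spaces $V(\la)$ have weight zero. Nearby cycles commute with Verdier duality, so $Z(V)$ is Verdier self-dual as a mixed sheaf when $V$ is irreducible.

\subsection{The coherent side}\label{ss:coh}

Let $\BC=G/B$, let $\Nt=T^*\BC\to\NC\subset\g$ be the Springer resolution, and let $\St$ be the derived fiber product $\Nt\times^L_\g\Nt$. Write $\OC_\Delta$ for the structure sheaf of its diagonal.

\begin{thm}[{\cite[Theorem 1 and Proposition 53]{B3}}]\label{thm:bez}
There is a monoidal equivalence $D\simeq D^b\Coh^G(\St)$ which sends $Z(V)$ to $V\ot\OC_\Delta$. It intertwines Frobenius with pullback along the dilation of $\g$ by $q^{\pm1}$.
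\end{thm}

The sign in the exponent depends on conventions, and will be fixed by a computation below.

Let $D_{\mathrm{IW}}$ be the Iwahori--Whittaker category. It is a left $D$-module, with a $t$-exact module functor $\Av\colon D\to D_{\mathrm{IW}}$. This functor identifies the heart of $D_{\mathrm{IW}}$ with the Serre quotient of $\PC$ by certain $\IC_w$ of positive length \cite[Theorem 2]{AB}. Let $A$ be the noncommutative Springer resolution of \cite{BM}, a $G$-equivariant algebra which is finite over $\OC(\NC)$.

\begin{thm}[{\cite[Theorem 1]{AB}, \cite[Theorem 2]{B3}, \cite[Theorem 6.2.1]{BM}}]\label{thm:iw}
There are equivalences
\[
D_{\mathrm{IW}}\simeq D^b\Coh^G(\Nt)\simeq D^b(A\text{-}\mathrm{mod}^G)
\]
with the following properties.
\begin{enumerate}
\item The object $\Av(\one)$ corresponds to $\OC_{\Nt}$, and to a projective $A$-module.
\item The category $D$ acts by kernels on $\St$. In particular it preserves supports in $\NC$, and $Z(V)$ acts by $V\ot(-)$.
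\item The perverse $t$-structure corresponds to the perverse coherent $t$-structure on $A$-modules. On complexes supported at $0\in\NC$, this is a shift of the standard $t$-structure.
\end{enumerate}
\end{thm}

\subsection{The regular quotient}

Let $\PC^0$ be the Serre quotient of $\PC$ by all $\IC_w$ with $\ell(w)>0$. It is monoidal under ${}^pH^0(-*-)$. Let $H\subset G$ be the centralizer of a regular nilpotent element. Then $H=Z_G\times H_u$, where $Z_G$ is the center of $G$ and $H_u$ is connected and unipotent.

\begin{thm}[\cite{B1,B2}; see also \cite{AR}]\label{thm:reg}
There is a monoidal equivalence $\PC^0\simeq\Rep H$. The resulting functor $\Gamma\colon\PC\to\Rep H$ sends $Z(V)$ to $V|_H$.
\end{thm}

Comparing simple objects, we see that the $\Gamma(\IC_\om)$, for $\om\in\Omega$, are all the characters of $H$.

\subsection{The isospectral commuting variety}

On the smooth variety $G\times^B(\bb\times\bb)$, the commutator $[\mu,\chi]$ is a section of the vector bundle with fiber $\nn$. Let $\KC$ be its Koszul complex.

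\begin{thm}[{\cite[Theorems 1.3.3 and 1.3.4, \S1.4]{Gi}}]\label{thm:ginz}
The variety $\XX$ is Cohen--Macaulay of dimension $\dim\g+r$. The hypercohomology of $\KC$ is concentrated in degree zero, where it is the bigraded algebra $\OC(\XX)$. The character of $\OC(\XX)$ is the right side of \eqref{eq:char} divided by $(1-q_2)^r$.
\end{thm}

\section{Examples for $GL_n$}\label{sec:examples}

\subsection{The case $n=2$}

Let $V$ be the standard representation. The trivial and the three-dimensional adjoint representation occur in \eqref{eq:char} with multiplicities $1/(1-q_1)^2$ and $(q_1+q_2-q_1q_2)/(1-q_1)^2$. So the bigraded endomorphism ring of $\VC$ has Hilbert series
\[
\frac{1+q_1}{(1-q_1)^2}+\frac{q_2}{1-q_1}.
\]
The diagrammatic computation in \cite[\S A.8]{E} gives $R\oplus R\chi\oplus(R/\alpha)\mu$, where $R$ is a polynomial ring in two variables and $\alpha$ is the root. The two answers agree.

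\subsection{Exterior powers}

Take $V_\la=\Lambda^mV$, so that $\Gr^\la$ is a Grassmannian. The type of the bundle obtained by modifying along a subspace $L$ records the dimensions of the intersections of $L$ with cyclic intervals of coordinates. Hence the nonempty $\Pi^\la_w$ are the positroid varieties \cite{KLS}.

For $m=1$ they are the coordinate subspaces $\PP^{n-1-|X|}$, one for each proper subset $X\subset\Z/n\Z$. The corresponding $B_w$ therefore appears once in each degree $k$ with $|k|\le n-1-|X|$ and $k\equiv n-1-|X|$ modulo $2$. These are the terms of Elias's complex \cite[\S8.3]{E}.

The first case not covered by \cite{E} is $n=4$, $m=2$. There are 33 positroid varieties. The last column lists the multiplicities of $B_w$ in degrees $-d_w,-d_w+2,\dots,d_w$.
\[
\begin{array}{c|c|l|l}
\ell(w)&\text{number of }w&\Pi^\la_w&\text{multiplicities}\\ \hline
0&1&\text{the Grassmannian}&1,1,2,1,1\\
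1&4&\text{a quadric cone}&1,2,2,1\\
2&8&\PP^2&1,1,1\\
2&2&\PP^1\times\PP^1&1,2,1\\
3&12&\PP^1&1,1\\
4&6&\text{a point}&1
\end{array}
\]

\section{Wakimoto filtrations}\label{sec:wak}

\subsection{Preserving perversity}

An object which commutes with the finite braid group cannot tell one Weyl chamber from another. This is the idea of the next lemma.

\begin{lemma}\label{lem:chamber}
Suppose that $M$ is Wakimoto filtered and commutes with $\nabla_s$ for each simple $s\in W_\fin$. Then, for each $w\in W$, the object $M*\nabla_w$ is a successive extension of objects $\Delta_y*\nabla_z$, and $M*\Delta_w$ is a successive extension of objects $\nabla_y*\Delta_z$. Consequently $M$ is exact.
\end{lemma}

\begin{proof}
Let $x\in W_\fin$ and $\la\in\overline{C_0}$. The lengths add in both factorizations $xt_\la=t_{x\la}x$, so $\nabla_x*\nabla_{t_\la}\cong\nabla_{t_{x\la}}*\nabla_x$. Thus conjugation by $\nabla_x$ takes the family $J^{C_0}$ to the family $J^{xC_0}$. Since $M$ is invariant under these conjugations, it has a filtration by the $J^C_\la$ for \emph{every} chamber $C$.

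Given $w$, let $C$ be the chamber containing $wA_0$. Counting the walls between $A_0$ and $\nu+wA_0$ shows that $\ell(t_\nu w)=\ell(t_\nu)+\ell(w)$ for $\nu\in\overline C$. Given $\la$, choose $\nu\in\overline C$ such that $\nu-\la\in\overline C$. Then
\[
J^C_\la*\nabla_w\cong\Delta_{t_{\la-\nu}}*\nabla_{t_\nu w},\qquad J^{-C}_\la*\Delta_w\cong\nabla_{t_{\la-\nu}}*\Delta_{t_\nu w}.
\]
This gives the two filtrations, so $M*\nabla_w$ and $M*\Delta_w$ are perverse. Finally, ${}^pD^{\le0}$ is generated under extensions by the $\Delta_w[i]$ with $i\ge0$, and ${}^pD^{\ge0}$ by the $\nabla_w[-i]$ with $i\ge0$. Hence $M*(-)$ preserves both.
\end{proof}

\subsection{Negative exts}

\begin{proof}[Proof of Theorem \ref{thm:homs}(2)]
Call a graded Frobenius module \emph{light} if its part of degree $i$ has weights at most $i$, for all $i$. By \eqref{eq:dict}, we must show that
\[
\Ext^*(\IC_x*Z(U),Z(U')*\IC_y)\cong\Ext^*(\IC_x*\IC_y^\vee,Z(U^*\ot U'))
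\]
is light. The object $\IC_x*\IC_y^\vee$ is pure of weight zero. By pointwise purity it is a successive extension of objects $\Delta_w[j](j/2)$ tensored with Frobenius modules of weight zero; here $(j/2)$ is a Tate twist. So it is enough to show that $\Ext^*(\Delta_w,Z(V))$ is light for all $w$ and $V$.

This space is $\Ext^*(\one,Z(V)*\nabla_{w^{-1}})$. For $M=Z(V)$ the proof of Lemma \ref{lem:chamber} respects Frobenius, and all multiplicity spaces have weight zero. Hence it suffices to treat
\[
\Ext^*(\one,\Delta_y*\nabla_z)\cong\Ext^*(\Delta_{z^{-1}},\Delta_y).
\]
The composition factors of $\Delta_y$ have weights at most zero, and $\Ext^i(\Delta_{z^{-1}},\IC_x)$ is pure of weight $i$ for every $x$. So this last space is light.
\end{proof}

\subsection{Central objects lie in $\Wak$}

The following proves Theorem \ref{thm:image}(3).

\begin{prop}\label{prop:wak}
If $M\in D$ commutes with every $J_\la$, then $M\in\Wak$.
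\end{prop}

\begin{proof}
An object has stalks only along a set $Y$ of orbits if and only if it lies in the triangulated subcategory generated by the $\Delta_y$ with $y\in Y$. For simple $s$, the object $\Delta_w*\Delta_s$ lies in the subcategory generated by $\Delta_w$ and $\Delta_{ws}$, and similarly on the left. So there is a finite set $Y\subset W$ such that, for every $w$, the stalks of $\Delta_w*M$ lie along $wY$ and those of $M*\Delta_w$ lie along $Yw$.

Take $\nu$ far from all walls, in the chamber where $J_\nu=\Delta_{t_\nu}$. The stalks of $J_\nu*M\cong M*J_\nu$ lie along $t_\nu Y\cap Yt_\nu$. Suppose that $t_\nu t_\la x=t_{\la'}x't_\nu$, where $t_\la x$ and $t_{\la'}x'$ lie in $Y$ and $x,x'\in W_\fin$. Then $x=x'$ and $\nu-x\nu=\la'-\la$. The right side is bounded independently of $\nu$, so $x=1$. Thus $J_\nu*M$ is built from the objects $\Delta_{t_{\nu+\la}}=J_{\nu+\la}$. Now convolve with $J_{-\nu}$.
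\end{proof}

\section{Morphisms between central complexes}\label{sec:homs}

\subsection{The endomorphisms of the diagonal}

Let $\mathbf E^i=\Ext^i_{\St}(\OC_\Delta,\OC_\Delta)$, computed without equivariance. By Theorem \ref{thm:bez},
\begin{equation}\label{eq:E}
\Ext^i_D(Z(U),Z(U'))\cong\Hom_G(U,U'\ot\mathbf E^i).
\end{equation}

\begin{prop}\label{prop:E}
One has $\mathbf E^i=0$ for $i$ odd. There is a $G$-equivariant isomorphism of algebras $\mathbf E\cong S$ which takes $\mathbf E^{2a}$ to $\bigoplus_bS^{a,b}$. For the grading by dilations of $\g$, the summand $S^{a,b}$ has degree $b-a$.
\end{prop}

\begin{proof}
The algebra $\mathbf E$ is the Hochschild cohomology of $\Nt$ relative to $\g$. Let $T$ be the relative tangent complex of $\Nt\to\g$. By the Hochschild--Kostant--Rosenberg theorem for morphisms \cite{BF}, the Hochschild complex has a canonical multiplicative filtration, whose associated graded is $\bigoplus_a\Sym^a(T[-1])$. The $a$-th summand lives in degrees at least $a$, so there is no issue of convergence.

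The variety $\Nt$ is the zero locus, in $\BC\times\g$, of a regular section of the bundle with fiber $\g/\nn$. Therefore $T$ is the complex in degrees $0$ and $1$ whose fiber at $(\bb,\mu)$ is
\[
\g/\bb\longrightarrow\g/\nn,\qquad\xi\mapsto[\xi,\mu].
\]
An invariant form identifies $\g/\bb$ with $\nn^*$, and $\g/\nn$ with the linear functions of a variable $\chi\in\bb$. The differential sends $\xi$ to the function $\langle[\xi,\mu],\chi\rangle=\langle\xi,[\mu,\chi]\rangle$. The term $\Lambda^i(\g/\bb)\ot\Sym^{a-i}(\g/\nn)$ of $\Sym^a(T[-1])$ lies in degree $2a-i$. So, if $\KC_0$ denotes the restriction of $\KC$ to $G\times^B(\nn\times\bb)$, then
\begin{equation}\label{eq:shear}
H^{j}\big(\Nt,\Sym^a(T[-1])\big)=\text{the part of $\chi$-degree $a$ in }H^{j-2a}(\KC_0).
\end{equation}

The variety $G\times^B(\nn\times\bb)$ is the zero fiber of the smooth map $G\times^B(\bb\times\bb)\to\ft$ which takes the eigenvalues of $\mu$. By Theorem \ref{thm:ginz},
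\[
R\Gamma(\KC_0)\cong\OC(\XX)\ot^L_{\OC(\ft)}\kk.
\]
The zero fiber of $\XX\to\ft$ is finite over the set of commuting pairs with $\mu$ nilpotent. That set is a finite union of vector bundles over nilpotent orbits, each of total dimension $\dim\g$. So the fiber has codimension $r$. As $\XX$ is Cohen--Macaulay, the $r$ eigenvalues form a regular sequence. Hence $R\Gamma(\KC_0)=S$, in degree zero. This also proves \eqref{eq:char}.

By \eqref{eq:shear}, the $a$-th graded piece of the Hochschild complex has cohomology only in degree $2a$. The spectral sequence degenerates, with one piece in each even degree, and so $\mathbf E\cong S$ as algebras. Finally, linear functions of $\mu$ have dilation degree $1$, the bundle $\g/\nn$ has degree $-1$, and $\g/\bb$ has degree $0$. Their bidegrees $(a,b)$ are $(0,1)$, $(1,0)$ and $(1,1)$.
\end{proof}

\subsection{Weights}

\begin{proof}[Proof of Theorem \ref{thm:homs}(1)]
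Filter $\Ext^{2a}(Z(U),Z(U'))$ by the ideals $\bigoplus_{b'\ge b}S^{*,b'}$, using \eqref{eq:E}. We claim that Frobenius preserves this filtration, and has weight $2a-2b$ on the $b$-th graded piece. Given the claim, the filtration is the weight filtration. The theorem then follows from \eqref{eq:dict} with $k=2a-2b$ and $k+c=2a$.

By duality we may assume that $U$ is trivial and $U'=V$ is irreducible. We may also assume that $V$ has a nonzero weight space of weight zero, since otherwise $Z_G$ acts nontrivially on $V$ and all the groups vanish.

Under Theorem \ref{thm:bez}, the Frobenius structure of $Z(V)$ differs from the natural dilation structure of $V\ot\OC_\Delta$ by an automorphism. This is a unit of $(\End V\ot\OC(\NC))^G$, hence a nonzero scalar plus terms with $b>0$. So Frobenius preserves the filtration, and there are constants $\gamma\in\kk^\times$ and $\epsilon=\pm1$ such that it acts on the $b$-th graded pieces
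\[
\text{of }\Ext^{2a}(\one,Z(V))\text{ by }\gamma q^{\epsilon(a-b)},\qquad\text{and of }\Ext^{2a}(Z(V),\one)\text{ by }\gamma^{-1}q^{\epsilon(a-b)}.
\]
The sign $\epsilon$ does not depend on $V$. The space $\Ext^2(\one,\one)$ is the second equivariant cohomology of a point, which has weight $2$. It contains the eigenvalues of $\chi$, which have $(a,b)=(1,0)$. Hence $\epsilon=1$.

Verdier duality identifies $\Hom(\one,Z(V))$ with $\Hom(Z(V),\one)$ as Frobenius modules. On the other side these spaces are $(V\ot\OC(\NC))^G$ and $(V^*\ot\OC(\NC))^G$. They are nonzero by Kostant's theorem, and they have the same graded dimension, by the Chevalley involution. Comparing the largest eigenvalues gives $|\gamma|=|\gamma|^{-1}$. This proves the claim.
\end{proof}

\section{The essential image}\label{sec:image}

Exact objects are perverse, and they are closed under convolution, sums and summands. They are also closed under duals: the functor $M^\vee*(-)$ is both left and right adjoint to $M*(-)$, so it is $t$-exact when the latter is.

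The plan is to embed the exact objects in $\Rep H$, to show that they form a finite extension of $\Rep G$, and then to use the fundamental group of $G$.

\subsection{Passing to the regular quotient}

\begin{lemma}\label{lem:ff}
An exact object has no subobject or quotient of the form $\IC_w$ with $\ell(w)>0$. The functor $\Gamma$ is fully faithful on exact objects.
\end{lemma}

\begin{proof}
Let $M$ be exact, and choose a simple reflection $s$ with $ws<w$. Then $\IC_w*\IC_s\cong\IC_w[1]\oplus\IC_w[-1]$. Since $\IC_s$ is its own dual,
\begin{gather*}
\Hom(\IC_w,M)\subset\Hom(\IC_w*\IC_s[1],M)=\Hom(\IC_w[1],M*\IC_s),\\
\Hom(M,\IC_w)\subset\Hom(M,\IC_w*\IC_s[-1])=\Hom(M*\IC_s,\IC_w[-1]).
\end{gather*}
Both spaces on the right vanish because $M*\IC_s$ is perverse.

By definition, $\Hom_{\PC^0}(M,N)$ is the colimit of the spaces $\Hom(M',N/N')$, where $M/M'$ and $N'$ have only composition factors of positive length. If $M$ and $N$ are exact, the first statement forces $M'=M$ and $N'=0$.
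\end{proof}

\subsection{A finiteness property}

\begin{lemma}\label{lem:finite}
There is a single finite-dimensional $H$-module $Q$ with the following property. For every exact $M$ there is some $V\in\Rep G$ such that $\Gamma(M)$ is a direct summand of $V\ot Q$.
\end{lemma}

\begin{proof}
Identify $D_{\mathrm{IW}}$ with $D^b(A\text{-}\mathrm{mod}^G)$ as in Theorem \ref{thm:iw}. Put $P=\Av(\one)$ and $X=\Av(M)=M*P$. We first show that $X$ is a projective module.

The exact object $M^\vee$ acts $t$-exactly on $D_{\mathrm{IW}}$, since every object of the heart comes from $\PC$. It also preserves supports. By Theorem \ref{thm:iw}(3), if $L$ is an equivariant $A$-module supported at $0\in\NC$, then $M^\vee*L$ is again a module. As $P$ is projective,
\[
\Hom(X,L[i])=\Hom(P,M^\vee*L[i])=0\qquad\text{for }i\ne0.
\]
Let $\overline A$ be the largest semisimple quotient of the fiber of $A$ at $0$. Taking $L=V\ot\overline A$ for all $V\in\Rep G$, we find that the nonequivariant groups $\Ext^i_A(X,\overline A)$ vanish for $i\ne0$. So the minimal projective resolution of the localization of $X$ at $0$ has a single term, in degree zero. The set of points of $\NC$ near which $X$ fails to be a projective module is closed and $G$-stable, and does not contain $0$. It is therefore empty.

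The module $X$ is an equivariant quotient of $V\ot A$ for some $V$. Since $X$ is projective and $G$ is reductive, this surjection splits equivariantly. Thus $\Av(M)$ is a summand of $Z(V)*A$. Choose $N\in\PC$ with $\Av(N)\cong{}^pH^0(A)$. Taking perverse cohomology, we see that $\Av(M)$ is a summand of $\Av(Z(V)*N)$. The functor $\Gamma$ factors through $\Av$, so $Q=\Gamma(N)$ has the required property.
\end{proof}

\subsection{Classifying exact objects}

The category $\Rep H$ is not semisimple, but its indecomposable objects are governed by a proreductive group.

\begin{thm}[{\cite[\S19]{AK}, \cite{OS}}]\label{thm:AK}
There are a proreductive group $\widehat H$ and a homomorphism $H\to\widehat H$ with two properties. Restriction is a bijection from isomorphism classes of irreducible $\widehat H$-modules to isomorphism classes of indecomposable $H$-modules. Every homomorphism from $H$ to a reductive group factors through $\widehat H$.
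\end{thm}

By the Krull--Schmidt theorem, one $\widehat H$-module is a summand of another if and only if this holds after restriction to $H$.

\begin{proof}[Proof of Theorem \ref{thm:image}(1)]
The objects $Z(V)*\IC_\om$ are exact. We prove the converse in three steps.

\emph{Step 1.} Extend $H\subset G$ to a homomorphism $p\colon\widehat H\to G$. We claim that $p$ is surjective. Let $K$ be its image, a reductive subgroup containing $Z_G$. For irreducible $V\in\Rep G$, Lemma \ref{lem:ff} and Theorem \ref{thm:bez} give
\[
\End_H(V)=\End(Z(V))=(\End V\ot\OC(\NC))^G.
\]
This algebra is finite-dimensional and nonnegatively graded, with $\kk$ in degree zero, so it is local. Hence $V$ is indecomposable over $H$, and irreducible over $K$. If $V^K\ne0$, then $V$ is one-dimensional and trivial on $Z_G$, so it is trivial. The affine variety $G/K$ therefore has only constant functions, and $K=G$.

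\emph{Step 2.} Let $M$ be exact and indecomposable. By Lemma \ref{lem:ff}, $\Gamma(M)$ is indecomposable, so it is the restriction of an irreducible $\widehat H$-module $E$. We claim that $\ker p$ has finite image in $GL(E)$.

Extend the module $Q$ of Lemma \ref{lem:finite} to $\widehat H$. The convolution powers of $M$ are exact, so each $E^{\ot k}$ is a summand of $V_k\ot Q$ for some $V_k\in\Rep G$. The group $\ker p$ acts trivially on $V_k$. So, as functions on $\ker p$, the matrix coefficients of all the $E^{\ot k}$ lie in the span of the matrix coefficients of $Q$. They span the coordinate ring of the closure of the image of $\ker p$ in $\End(E)$. This ring is therefore finite-dimensional, which proves the claim.

\emph{Step 3.} Let $\widetilde G$ be the image of $\widehat H$ in $G\times GL(E)$. By the first two steps, $\widetilde G\to G$ is surjective with finite kernel. The derived group $G'$ of $G$ is simply connected, so it lifts to $\widetilde G$. The connected group $H_u\subset G'$ has only one lift to $\widetilde G$. Hence the action of $H_u$ on $\Gamma(M)$ extends to an action of $G'$ on $E$.

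Since $\Gamma(M)$ is indecomposable, $Z_G$ acts on it by a character. So $\Gamma(M)$ is indecomposable over $H_u$, and $E$ is irreducible over $G'$. Choose an irreducible $G$-module $V$ which restricts to this $G'$-module. Then $\Gamma(M)$ is $V|_H$ tensored with a character of $H$. That is, $\Gamma(M)\cong\Gamma(Z(V)*\IC_\om)$ for some $\om\in\Omega$. Lemma \ref{lem:ff} gives $M\cong Z(V)*\IC_\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:image}(2)]
Condition (a) implies (b) and (c) by \S\ref{ss:central}. Under either (b) or (c), the object $M$ is exact and lies in $\Wak$, by Proposition \ref{prop:wak} or Lemma \ref{lem:chamber}. Write $M$ as in part (1). Its class in $\Z[W]$ is $\sum_\om\ch(V_\om)\,\om$, and there is no cancellation in this sum. The class lies in $\Z[\Lambda]$, so each $\om$ which occurs is a translation of length zero. Such a translation is by a character $\la$ of $G$, and then $\IC_\om=J_\la=Z(\kk_\la)$.
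\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:image}(4)]
Let $\mathcal F$ be an equivariant perfect complex on $\g$, and let $M_{\mathcal F}$ be the tensor product of $\OC_\Delta$ with the pullback of $\mathcal F$ to $\St$. Convolution with $M_{\mathcal F}$, on either side, is the tensor product with this pullback. So $M_{\mathcal F}$ lies in the Drinfeld center.

Let $\g'=[\g,\g]$, and take $\mathcal F$ to be the cone of the section $\OC_\g\to\g'\ot\OC_\g$ given by the projection $\g\to\g'$. Then $M_{\mathcal F}$ is the cone of a nonzero map $\one\to Z(\g')$. It is perverse because $\one$ is simple. Its class $\ch(\g')-1$ is not the character of a representation.
\end{proof}

\subsection{Consequences for complexes}

Write $\langle k\rangle$ for $(k)[-k]$, the shift which preserves perverse complexes.

\begin{cor}\label{cor:graded}
An object of $\HC$ preserves perverses if and only if it is a direct sum of objects $\GC(V)B_\om\langle k\rangle$ with $\om\in\Omega$. An object which is Wakimoto filtered, and which commutes with the Rouquier complexes of the finite simple reflections, is isomorphic to some $\GC(V)$.
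\end{cor}

\begin{proof}
Exactness can be tested on simple objects, so a complex preserves perverses if and only if its image in $D$ is exact. Endomorphism algebras in $D$ are finite-dimensional. It follows that $\For$ preserves indecomposability, and that two lifts of an indecomposable object differ by some $\langle k\rangle$. So Theorem \ref{thm:image} gives the first statement, and gives the second up to shifts of the summands. The Wakimoto filtration involves no shifts, and the class of the object in the Hecke algebra shows that none occur.
\end{proof}

\begin{remark}
The complex $\VC$ satisfies the hypotheses of the second statement, by \cite[\S8.7 and \S9.2]{E}. So it preserves perverses, which is property (h) of \cite{E}. That property only needs Lemma \ref{lem:chamber}.
\end{remark}

\section{The terms of a central complex}\label{sec:terms}

\subsection{A formula in the Hecke algebra}

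Let $\mathbb H$ be the affine Hecke algebra, with $v=q^{-1/2}$, standard basis $H_w=v^{\ell(w)}T_w$, and Kazhdan--Lusztig basis $\underline H_w=[B_w]$. The inverse Kazhdan--Lusztig polynomials $Q_{w,y}$ are defined by
\[
H_y=\sum_w(-v)^{\ell(y)-\ell(w)}Q_{w,y}(v^{-2})\,\underline H_w.
\]
Fix $\la$, put $d=\dim\Gr^\la$, and let
\[
\zeta=[\GC(V_\la)]=\sum_yr_y(v)H_y.
\]
This is Bernstein's central element, and it is bar-invariant. By the Wakimoto filtration, $\zeta$ is an integer combination of products of the elements $H_s^{\pm1}$ and $H_\om$. Hence $r_y\in\Z[v-v^{-1}]$, and $r_y(-v)=r_y(v^{-1})$.

Let $m_{w,k}$ be the multiplicity of $B_w(k)$ in homological degree $k$, and put $m_w(v)=\sum_km_{w,k}v^k$. The complex is perverse, so no other shifts occur, and $\zeta=\sum_wm_w(-v)\underline H_w$. Comparing coefficients and replacing $v$ by $-v$, we obtain
\begin{equation}\label{eq:mw}
m_w(v)=\sum_yr_y(v^{-1})\,v^{\ell(y)-\ell(w)}\,Q_{w,y}(v^{-2}).
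\end{equation}

\subsection{Moving a Hecke operator}

Let $f_\la$ be the trace of Frobenius on the intersection complex of $\overline{\Gr^\la}$, normalized to be $1$ on the open orbit. View $\mathbb H$ as an algebra of functions on $\Fl(\F_q)$. The pushforward of $\zeta$ to $\Gr(\F_q)$ is then $v^df_\la$. By the theorem of Bernstein and Lusztig, a central element is determined by its pushforward.

\begin{lemma}\label{lem:count}
For each $y\in W$ one has $\displaystyle v^d\sum_{x\in\Gr(\F_q),\ u(x)=E_y}f_\la(x)=v^{\ell(y)}r_y(v^{-1})$.
\end{lemma}

\begin{proof}
Let $\mathbb M$ be the vector space with basis $\{E_y\}$. Summing over modifications gives commuting actions on $\mathbb M$ of Iwahori--Hecke algebras at $0$ and at $\infty$, and of the spherical Hecke algebra at $1$. Let $\mathsf T$ be the operator at $1$ with kernel $v^df_\la$. The left side of the lemma is the coefficient of $E_y$ in $\mathsf T(E_e)$.

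The point counts of open Richardson varieties are the $R$-polynomials. So the action at $0$ satisfies $E_e\cdot T_w=\sum_yR_{y,w}(q)E_y$. Comparing with the identity $T_w=\sum_yR_{y,w}(q)q^{\ell(y)}\overline{T_y}$, we get
\begin{equation}\label{eq:radon}
E_e\cdot\overline{H_y}=v^{\ell(y)}E_y.
\end{equation}
Thus $E_e$ freely generates $\mathbb M$ over the algebra at $0$, and by symmetry over the algebra at $\infty$. Each of these algebras is therefore the commutant of the other. Since $\mathsf T$ commutes with both, it is the action at $0$ of a central element $\zeta'$.

To identify $\zeta'$, forget the Borel reduction at $0$. The image of $E_e\cdot h$ is then the result of modifying the trivial bundle at $0$, with kernel the pushforward of $h$ to $\Gr$. This image determines the pushforward, by the same unitriangularity as above. The translation of $\PP^1$ which takes $0$ to $1$ fixes $\infty$. It acts trivially on isomorphism classes of bundles with a Borel reduction at $\infty$, because each class is induced from a bundle for the maximal torus. So modification at $1$ has the same effect as modification at $0$. Hence $\zeta'$ has pushforward $v^df_\la$, and $\zeta'=\zeta$.

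Finally, $\zeta=\overline\zeta=\sum_yr_y(v^{-1})\overline{H_y}$. Now apply \eqref{eq:radon}.
\end{proof}

\subsection{Intersection cohomology}

\begin{proof}[Proof of Theorem \ref{thm:terms}]
Consider the stack of modifications at $1$ of type at most $\la$. It has two projections to $\Bun$. Each is locally trivial in the smooth topology, with fiber a Schubert variety in $\Gr$. The stratum $\Bun^e$ is open, and is the classifying stack of the maximal torus $\check T$. Its preimage under the first projection is $\overline{\Gr^\la}/\check T$, on which the second projection is $u$.

So, locally in the smooth topology, $u\colon\overline{\Gr^\la}\to\Bun$ is the projection from a product. It follows that $\Pi^\la_w$ is empty or has pure dimension $d_w$. It also follows that, up to shift, its intersection complex is the tensor product of the one on $\overline{\Gr^\la}$ with the pullback of the one on $\overline{\Bun^w}$. The trace of Frobenius on the latter at $E_y$ is $Q_{w,y}(q)$; see \cite[\S5]{KL} and \cite{KT}. By the trace formula, Lemma \ref{lem:count} and \eqref{eq:mw},
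\begin{align*}
\sum_i(-1)^i\operatorname{Tr}\big(\mathrm{Fr},\IH^i(\Pi^\la_w)\big)
&=\sum_yQ_{w,y}(q)\sum_{u(x)=E_y}f_\la(x)\\
&=v^{-d_w}m_w(v)=\sum_km_{w,k}\,q^{(d_w-k)/2}.
\end{align*}
This holds with $q$ replaced by any of its powers. Since $\Pi^\la_w$ is projective, $\IH^i$ is pure of weight $i$. Hence $m_{w,k}=\dim\IH^{d_w-k}(\Pi^\la_w)$. By Poincar\'e duality this equals $\dim\IH^{d_w+k}(\Pi^\la_w)$.
\end{proof}

\end{document}
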